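\documentclass[a4paper]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\e}{\eta}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\G}{\Gamma}
\newcommand{\p}{\mathbf p}
\newcommand{\1}{\mathbf 1}
\newcommand{\sle}{\mathrm{SLE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ann}{Ann}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{facts}{Facts}

\title{Absolute Continuity of Frontiers and Singularity of Backbones\\ in Planar Nearcritical Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scaling limits of nearcritical percolation on the triangular lattice are singular with respect to the critical limit, and one exploration path suffices to see this. We prove that the singularity disappears on the outer boundary of the path. Its law is equivalent to that of an $\sle_{8/3}(-\frac43;-\frac23)$ curve, and the density has moments of all orders. Lowest crossings, external perimeters of macroscopic clusters and pivotal sets are likewise equivalent to their critical versions. All this follows from one lattice inequality, which compares the critical and off-critical probabilities of any event whose pivotal sites have three long arms. In the opposite direction, we show that scaling limits of the backbone with different parameters are mutually singular.
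\end{abstract}

\begin{small}
\noindent\textit{AMS Mathematics Subject Classification 2020:} 60K35, 82B43, 60G30, 60J67\\
\textit{Keywords:} nearcritical percolation, absolute continuity, frontier, backbone, massive SLE
\end{small}

\section{Introduction}

Consider site percolation on the triangular lattice of mesh size $\e$ with parameter $\frac12+\la\e^{3/4}$. As $\e\to0$, this model has a scaling limit. Garban, Pete and Schramm \cite{gps18} constructed it in terms of quad crossings, and Yao \cite{y26} recently did so in terms of interfaces. By the work of Kesten \cite{k87}, its arm exponents do not depend on $\la$. One would therefore like to describe nearcritical objects by a density with respect to the critical ones, about which SLE gives very precise information.

The known results on this question are negative. Nolin and Werner \cite{nw09} proved that the limit of nearcritical exploration paths is singular with respect to $\sle_6$. Aumann extended this to two different nearcritical parameters \cite{a11}. He also proved that the full scaling limits are mutually singular on a large class of lattices \cite{a13}; see also \cite[Theorem 13.4]{gps18}. On the other hand, the programme of Makarov and Smirnov \cite{ms10} leads one to expect that off-critical versions of $\sle_\kappa$ with $\kappa\le4$ are absolutely continuous. Results of this kind are known for massive loop-erased random walk \cite{cw21}, for the massive harmonic explorer \cite{p25} and for the Ising spin interface \cite{f26}. Garban and Kupiainen \cite{gk25} discuss related conjectures. Percolation contains curves in this range too, since its outer boundaries are of type $\sle_{8/3}$.

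We show that these curves are absolutely continuous, and that the backbone is singular. This decides the question for the five classical fractals of planar percolation.
\begin{center}
\begin{tabular}{llll}
\emph{set} & \emph{dimension} & \emph{nearcritical and critical law} & \\ \hline
cluster & $91/48$ & singular & Theorem \ref{thm:bb}\\
exploration path & $7/4$ & singular & \cite{nw09}\\
backbone & $1.643\ldots$ & singular & Theorem \ref{thm:bb}\\
frontier & $4/3$ & equivalent & Theorem \ref{thm:sle}\\
pivotal set & $3/4$ & equivalent & Corollary \ref{cor:equiv}
\end{tabular}
\end{center}
The equivalence comes from an estimate on the lattice, Theorem \ref{thm:main}. It implies that even an observer who sees every tile of the lowest crossing cannot decide, with error probability tending to zero, whether $\la=0$. The estimate also applies to arbitrarily unlikely events and outside the critical window.

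The dividing dimension $3/2$ is suggested by the argument of \cite{nw09}. A set of dimension $d$ meets about $r^{-d}$ squares of size $r$, each of which has a bias of order $r^{3/4}$. The total bias exceeds the fluctuations if $d>3/2$. For $d<3/2$, this only shows that one particular test fails. The difficulty in excluding all tests is that the frontier cannot be explored by itself. Whether a given path is the lowest crossing depends on a two-dimensional region below it, and the usual algorithm for finding it runs along the exploration path, whose law is singular.

We proceed as follows. The derivative of a probability in the parameter is a covariance with the sum of all centred colours. For the events we consider, the tiles without three long arms can be deleted from that sum. What remains is a discrete anticipating (Skorokhod) integral, and we bound all its exponential moments by an expansion over spanning forests. The expansion converges because the arm exponents satisfy $2\cdot\frac54-\frac23<2$.

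Deducing quasi-invariance from exponential moments of a divergence is an idea from analysis on Wiener space, due to Cruzeiro \cite{c83}. Hierarchies of disjoint annuli were used for other multi-point estimates in \cite{gps10} and \cite{ki14}, and summation over nearest-neighbour graphs appears in the theory of the Coulomb gas \cite{gp77}. Our singularity proofs use the counting argument of \cite{nw09,a13}, decoupling by circuits as in \cite{k86}, and the backbone exponent of Nolin, Qian, Sun and Zhuang \cite{nqsz}. Since the values of the exponents matter, we treat only the triangular lattice.

Section \ref{sec:results} contains the definitions and all statements. Section \ref{sec:proofs} contains the proofs.

\section{Results}\label{sec:results}

We identify the sites of the triangular lattice of mesh size $\e\le1$ with closed hexagonal tiles. Distances between tiles are measured between their centres. Under $P^\p_\e$, each tile $x$ is blue with probability $\p(x)$ and otherwise yellow, independently of the others. We set
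$$\ep(\p):=\sup_x|\p(x)-\tfrac12|$$
and always assume $\ep(\p)\le\frac14$. The critical measure, with $\p\equiv\frac12$, is denoted by $P^0_\e$. A \emph{nearcritical family} $(P^\la_\e)$ is given, for small $\e$, by
$$\p(x)=\tfrac12+\la_\e(x)\,\e^{3/4}\,,\qquad \sup_{\e,x}|\la_\e(x)|<\infty\,.$$
By the four-arm asymptotics of \cite{dglz}, this is the critical window of \cite{a13,gps18}. The parameter may be inhomogeneous and may change its sign.

Paths and circuits are self-avoiding. For $j\ge3$, let $A_j(z,r,R)$ be the event that the annulus $\{w:r<|w-z|<R\}$ is crossed by $j$ disjoint monochromatic paths, not all of the same colour. It depends only on the tiles with centre in the annulus. If $R<4r$, we let it be the sure event.

\begin{facts}
We use the following known results. They are stated for mesh size $1$ and hold uniformly in $\p$, in $z$ and in $1\le r\le R\le N_0\,\ep(\p)^{-4/3}$. The constants depend only on $N_0$.
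\begin{enumerate}
\item\label{f:arm} \emph{Polychromatic arms.} For $j=3,4,5,6$,
$$P^\p[A_j(z,r,R)]\le C\,(r/R)^{(j^2-1)/12}\,.$$
The exponents are $\frac23,\frac54,2,\frac{35}{12}$. They were computed in \cite{sw01}, and the critical bounds up to constants are in \cite{dglz}. The present form follows by quasi-multiplicativity, colour exchange and Kesten's comparison of arm probabilities below the characteristic length, which is of order $\ep(\p)^{-4/3}$. See \cite{k87} and \cite[Sections 4--7]{n08}.
\item\label{f:glue} \emph{Gluing.} The Russo--Seymour--Welsh (RSW) bounds hold at these scales. With probability at least $cR^{-5/4}$, a tile has four well-separated arms of alternating colour to prescribed boundary segments of a square of size $R$ around it. Such arms can be prolonged along corridors of fixed shape at the cost of a constant factor, by the generalised FKG inequality. See \cite{k87} and \cite[Section 4]{n08}.
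\item\label{f:bb} \emph{Two blue arms.} For $r\ge10$, the annulus is crossed by two disjoint blue paths with probability at least $c\,(r/R)^{3/8}$. Indeed, the corresponding exponent of the critical scaling limit exists \cite{bn11} and equals $0.3566\ldots<3/8$ \cite{nqsz}. Quasi-multiplicativity and Kesten's comparison apply as before.
\end{enumerate}
We also use the elementary properties of extremal crossings and circuits, see \cite[Chapter 2]{k82}.
\end{facts}

Let $D\subset\C$ be open and bounded, and let $D_\e$ be the set of tiles contained in $D$. Fix $\theta\in(0,\frac12]$ and put $\rho(x):=\theta\dist(x,\partial D)$. We call $x\in D_\e$ \emph{exposed} if $\rho(x)<8\e$, or if there are three disjoint monochromatic paths, not all of the same colour, which avoid $x$, start at neighbours of $x$ and reach distance $\rho(x)$ from $x$. This does not depend on the colour of $x$.

A function $X$ of the colours in $D_\e$ is called \emph{thin} (for $D$ and $\theta$) if changing the colour of a single tile which is not exposed never changes $X$. An event is thin if its indicator is. Any function of any number of thin functions is thin. Finally, set
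$$I(D):=\int_D\dist(z,\partial D)^{-1/2}\,d^2z\,.$$
This integral is finite if $\partial D$ has upper Minkowski dimension less than $3/2$. Our main result is the following inequality.

\begin{thm}\label{thm:main}
Assume $I(D)<\infty$. There is a constant $C=C(D,\theta)$ such that for all $\e$, all $\p$ and all non-empty thin events $B$,
$$\bigg|\Big(1+\log\frac1{P^\p_\e[B]}\Big)^{3/8}-\Big(1+\log\frac1{P^0_\e[B]}\Big)^{3/8}\bigg|\;\le\;C\,\ep(\p)\,\e^{-3/4}\,.$$
\end{thm}

For instance, thin events of critical probability $\e^{\alpha+o(1)}$ have probability $\e^{\alpha+o(1)}$ in the whole critical window, whether or not they are arm events. For scaling limits we obtain:

\begin{corol}\label{cor:equiv}
Assume $I(D)<\infty$, and let $(P^\mu_\e)$ and $(P^\la_\e)$ be nearcritical families. For every $\beta\in(0,1)$ there is $C_\beta$ such that
\begin{equation}\label{eq:holder}
P^\la_\e[B]\le C_\beta\,P^\mu_\e[B]^\beta
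\end{equation}
for all small $\e$ and all thin events $B$.

Let $X_\e$ be thin functions, for the same $D$ and $\theta$, with values in a Polish space. Suppose that their laws under $P^\mu_\e$ and $P^\la_\e$ converge along a sequence $\e_n\to0$. Then the two limits are mutually absolutely continuous, and both densities have finite moments of all orders.
\end{corol}

We now describe the examples. For an open axis-parallel square $Q$ and $s>0$, let $sQ$ be the concentric square scaled by $s$, and let $\Ann(Q):=Q\setminus\overline{\frac12Q}$. A circuit \emph{surrounds} a set if the set lies inside the circuit and meets none of its tiles. Circuits in $\Ann(Q)$ are always required to surround the hole. Let $\G_Q$ be the outermost blue circuit in $\Ann(Q)$, if there is one.

In the unit disc $\DD$, colour the tiles adjacent to $\DD_\e$ blue along the left arc from $-i$ to $i$, and yellow along the right arc. The exploration path $\gamma_\e$ is the interface between the clusters of these two arcs. Let $\ell_\e$ be the leftmost yellow path which joins the two ends of the right arc, using tiles of $\DD_\e$ and of that arc.

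The \emph{external perimeter} of a finite cluster is the innermost circuit of the opposite colour around it.

\begin{lem}\label{lem:thin}
The following are thin for some $\theta$ and all small $\e$. A path which does not exist is recorded as the empty set.
\begin{enumerate}
\item[(a)] For a rectangle $D$: the lowest and the highest horizontal blue crossing, and the set of tiles which are pivotal for the existence of such a crossing.
\item[(b)] For $D=\Ann(Q)$: the circuit $\G_Q$.
\item[(c)] For $D=\DD$: the path $\ell_\e$.
\item[(d)] For a disc $D$ and fixed $\de>0$: the collection of all external perimeters in $D$ of diameter at least $\de$, with their colours.
\end{enumerate}
\end{lem}

For a compact set $K\subset\overline\DD$, let $U(K)$ be the set of points which can be joined to the open right arc of $\partial\DD$ by a curve in $\overline\DD\setminus K$. The \emph{right frontier} of $K$ is the boundary of $U(K)$ relative to $\overline\DD$. At criticality, $\gamma_\e$ converges to $\sle_6$ \cite{s01,cn07}. By SLE duality \cite{z08,d09,ms16}, the right frontier of $\sle_6$ is a simple curve, namely an $\sle_{8/3}(-\frac43;-\frac23)$ from $i$ to $-i$. Its force points are next to $i$, and the weight $-\frac43$ is on the side of the right arc.

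\begin{thm}\label{thm:sle}
Let $\gamma$ be any sub-sequential scaling limit of $\gamma_\e$ under a nearcritical family. Then the law of the right frontier of $\gamma$ and the law of $\sle_{8/3}(-\frac43;-\frac23)$ are mutually absolutely continuous. Both densities have finite moments of all orders.
\end{thm}

Thus the frontier has every almost sure property of this SLE curve. In contrast, $\gamma$ itself is singular with respect to $\sle_6$ for constant $\la\ne0$.

We turn to the singular side. Let $D=(0,1)^2$, and regard all tiles outside $D_\e$ as blue. For $j\in\{1,2\}$, let $Z^j_\e$ be the set of blue tiles $x\in D_\e$ which are joined to the complement of $D_\e$ by $j$ blue paths having only $x$ in common. So $Z^1_\e$ is the cluster of the boundary and $Z^2_\e$ is its backbone.

To take scaling limits, we record the macroscopic circuits of these sets. Let $\mathcal I$ be the countable set of pairs $(Q,G)$, where $Q$ is an open axis-parallel square with rational corners and $G$ is a finite union of closures of such squares. For a set $Z$ of tiles, let $\Phi(Z)\in\{0,1\}^{\mathcal I}$ have coordinate $1$ at $(Q,G)$ if and only if some circuit of tiles of $Z$ lies in $Q$ and surrounds $G$. The product space is compact, so sub-sequential limits exist.

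\begin{thm}\label{thm:bb}
Let $(P^\mu_\e)$ and $(P^\la_\e)$ be nearcritical families such that, for some $\sigma>0$,
\begin{equation}\label{eq:gap}
\la_\e(x)-\mu_\e(x)\ge\sigma\qquad\text{for all $\e$ and all }x\in D_\e\,.
\end{equation}
Let $j\in\{1,2\}$. If the laws of $\Phi(Z^j_\e)$ under $P^\mu_\e$ and $P^\la_\e$ converge along a sequence $\e_n\to0$, then the two limits are mutually singular.
\end{thm}

The condition on the domain in Theorem \ref{thm:main} cannot be weakened.

\begin{thm}\label{thm:sharp}
Let $D$ be open and bounded with $I(D)=\infty$, and assume \eqref{eq:gap}. Then there are $\theta>0$ and thin functions $X_\e$ with values in $\{0,1\}^\N$ whose limit laws under $P^\mu_\e$ and $P^\la_\e$, along any common sequence, are mutually singular.
\end{thm}

Theorem \ref{thm:main} rests on three lemmas, in which the mesh size is $1$ and all constants are absolute. Let $m\ge1$ and $z\in\C$, and let $\Lambda$ be a set of tiles within distance $m$ of $z$. For $x\in\Lambda$, an \emph{arm of $x$} is a monochromatic path which avoids $x$ and leads from a neighbour of $x$ to distance at least $3m$ from $z$. We set
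\begin{equation}\label{eq:u}
\begin{aligned}
u_x&:=\1\{x\text{ has three disjoint arms, not all of the same colour}\}\,,\\
\xi_x&:=\1\{x\text{ is blue}\}-\p(x)\,.
\end{aligned}
\end{equation}
Note that $u_x$ does not depend on the colour of $x$.

A tile which is pivotal for $u_x$ need not have four alternating arms, because two arms of the same colour may pass through a gap of width two. We therefore define, for $R\ge8$,
$$A^*(y,R):=\bigcup_{0\le i\le\log_2R}A_4(y,2,2^i)\cap A_6(y,2^{i+1},R)\,.$$
For $R<8$, let $A^*(y,R)$ be the sure event. It depends only on the tiles $w$ with $2<|w-y|<R$.

\begin{lem}\label{lem:piv}
Let $x,y\in\Lambda$ be distinct, and let $R\le\frac13\min\{|x-y|,m\}$. If $y$ is pivotal for $u_x$, then $A^*(y,R)$ occurs. Moreover, $P^\p[A^*(y,R)]\le CR^{-5/4}$ for $R\le\ep(\p)^{-4/3}$.
\end{lem}

From now on, let $a:=5/8$. We will use that $\frac12\le a<\frac23$ and $2a=\frac54$.

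\begin{lem}\label{lem:multi}
Let $S\subseteq W\subseteq\Lambda$ with $W\neq\emptyset$, and let $1\le R\le\min\{m,\ep(\p)^{-4/3}\}$. Take a Euclidean minimal spanning tree of $W$ and delete the edges longer than $R$. Let $\mathsf F$ be the resulting forest and $q$ the number of its trees. Put $d(y):=\min\{R,\dist(y,W\setminus\{y\})\}$. Then
$$\Big|E^\p\Big[\prod_{y\in S}\xi_y\prod_{x\in W}u_x\Big]\Big|\;\le\;C^{|W|}\Big(R^{q}\prod_{e\in\mathsf F}|e|\prod_{y\in S}d(y)\Big)^{-a}\,.$$
\end{lem}

\begin{lem}\label{lem:exp}
Let $M_\Lambda:=\sum_{x\in\Lambda}g_x\xi_xu_x$ with deterministic $g_x\in[-1,1]$. For all $t\ge\ep(\p)$,
$$\log E^\p\big[e^{tM_\Lambda}\big]\le C\big(t^2m^{3/2}+t^{8/3}m^2\big)\,.$$
\end{lem}

Theorems \ref{thm:bb} and \ref{thm:sharp} need two more lemmas, for which we return to mesh size $\e$. Let $Q\subseteq D$ be a square of side length $r\le1$, let $\G$ be a circuit in $\Ann(Q)$, and let $j\in\{0,1,2\}$. Let $F_\G$ be the event that some blue circuit in $\Ann(\frac14Q)$ is joined to $\G$ by $j$ disjoint blue paths, where the tiles of $\G$ count as blue. It depends only on the tiles strictly inside $\G$. For $j=0$, it just says that there is a blue circuit in $\Ann(\frac14Q)$. We abbreviate $\phi_\e(\G):=P^\mu_\e[F_\G]$.

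\begin{lem}\label{lem:bias}
Assume \eqref{eq:gap}. There is $c_1>0$ such that for all $Q$ and $\G$ as above, and $\e/r$ small enough,
$$P^\la_\e[F_\G]\ge\phi_\e(\G)+c_1r^{3/4}\,.$$
\end{lem}

For $\de=2^{-l}r$ with $l\ge2$, divide $\overline Q$ into closed squares of side length $\de$. Let $G_\de(\G)$ be the union of those which $\G$ surrounds.

\begin{lem}\label{lem:approx}
Fix $Q$ and $j\in\{1,2\}$. There are deterministic functions $\psi_{\e}$ such that for every $\zeta>0$ and $\iota\in\{\mu,\la\}$,
$$\lim_{\de\to0}\,\limsup_{\e\to0}\,P^\iota_\e\big[\G_Q\text{ exists and }|\phi_\e(\G_Q)-\psi_\e(G_\de(\G_Q))|>\zeta\big]=0\,.$$
\end{lem}

\section{Proofs}\label{sec:proofs}

We first prove the statements on absolute continuity, and then those on singularity. The constants $c$ and $C$ may change from line to line.

\begin{proof}[Proof of Lemma \ref{lem:piv}]
We may assume $R\ge8$. Independence and Fact \ref{f:arm} give
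$$P^\p[A^*(y,R)]\le C\sum_{0\le i\le\log_2R}2^{-5i/4}\,(2^i/R)^{35/12}\le CR^{-5/4}\,.$$

Arms of different colours are automatically disjoint. Hence $u_x$ is determined by the four events that $x$ has $j$ disjoint arms of a given colour, $j\in\{1,2\}$. If $y$ is pivotal for $u_x$, it is pivotal for one of them, say for $j$ blue arms. All arms of $x$ start and end outside the disc of radius $R$ around $y$.

Colour $y$ blue and choose $j$ disjoint blue arms. By Menger's theorem, applied with $y$ yellow, there is a set of $j$ tiles, one of which is $y$, that meets every blue arm. So one chosen arm passes through $y$. If $j=2$, the other one passes through the second tile of this set, which we call $v$. Recolour $v$ yellow. Now $y$ is pivotal for the existence of a blue arm. Consequently there are four arms of alternating colour from $y$ to distance $R$ in the recoloured configuration.

If $j=1$ or $|v-y|\ge R$, then $A^*(y,R)$ occurs with $i=\lfloor\log_2R\rfloor$. Otherwise choose $i$ with $2^i\le|v-y|<2^{i+1}$. Neither of the two annuli belonging to $i$ contains $v$. The inner one is crossed by the four alternating arms. The outer one is crossed by the two yellow arms, and twice by each of the two chosen blue arms. Hence $A^*(y,R)$ occurs.
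\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:multi}]
For $0\le s<R$, join two points of $W$ if their distance is at most $s$, and call the connected components \emph{$s$-groups}. They are also the components formed by the edges of $\mathsf F$ of length at most $s$. Let $\mathcal K$ be the family of all sets which are an $s$-group for some $s$. It contains the singletons, and any two of its members are nested or disjoint. Thus $|\mathcal K|\le2|W|$.

For $K\in\mathcal K$, choose $x_K\in K$ and put
$$\Delta(K):=\max\{1,\diam K\}\,,\qquad d(K):=\min\{R,\dist(K,W\setminus K)\}\,.$$
Consider the possibly empty annulus
$$\mathsf A_K:=\{w:2\Delta(K)<|w-x_K|<d(K)/3\}\,.$$
It contains no point of $W$. Moreover, these annuli are pairwise disjoint. Indeed, if $K\cap K'=\emptyset$, then $|x_K-x_{K'}|\ge\max\{d(K),d(K')\}$. If $K\subsetneq K'$, then $d(K)\le\diam K'$, so $\mathsf A_K$ lies within distance $\frac43\diam K'$ of $x_{K'}$.

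Condition on the colours outside $W$. The conditional expectation of $\prod_S\xi_y\prod_Wu_x$ has modulus at most $1$. Suppose that it is not zero. This has two consequences.

First, $\prod_Wu_x=1$ for some colouring of $W$. The arms of $x_K$ then cross $\mathsf A_K$, so the event $A_3(x_K,2\Delta(K),d(K)/3)$ occurs for every $K\in\mathcal K$.

Second, let $y\in S$. As $\xi_y$ is centred, the product $\prod_Wu_x$ must depend on the colour of $y$. So, for some colouring of $W$, the tile $y$ is pivotal for some $u_x$ with $x\in W\setminus\{y\}$. By Lemma \ref{lem:piv}, $A^*(y,d(y)/3)$ occurs.

These events depend only on the respective annuli, and not on the colouring of $W$. We use the second event for the singletons in $S$ and the first one for all other $K$. Independence, Fact \ref{f:arm} and Lemma \ref{lem:piv} bound the modulus of the expectation by
\begin{equation}\label{eq:annuli}
C^{|W|}\exp\Big(-a\sum_{K\in\mathcal K}\log^+\frac{d(K)}{\Delta(K)}\Big)\prod_{y\in S}d(y)^{-a}\,.
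\end{equation}
Here we have written $d(y)^{-5/4}=d(y)^{-a}d(y)^{-a}$ and included one factor in the exponential.

For $1\le s<R$, a set $K\in\mathcal K$ satisfies $\Delta(K)\le s<d(K)$ if and only if it is an $s$-group of diameter at most $s$. The number of all $s$-groups is $q+\#\{e\in\mathsf F:|e|>s\}$. The diameter of a group is at most the total length of its edges. So at most $s^{-1}\sum_{e\in\mathsf F,|e|\le s}|e|$ groups have diameter larger than $s$. Therefore
\begin{align*}
\sum_{K\in\mathcal K}\log^+\frac{d(K)}{\Delta(K)}
&\ge\int_1^R\Big(q+\#\{e\in\mathsf F:|e|>s\}-\frac1s\sum_{e\in\mathsf F,\,|e|\le s}|e|\Big)\frac{ds}s\\
&\ge q\log R+\sum_{e\in\mathsf F}\log|e|-|W|\,,
\end{align*}
because $|e|\int_{|e|}^\infty s^{-2}ds=1$. We insert this into \eqref{eq:annuli} to finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exp}]
We first show that there is $\tau_0\in(0,1)$ such that
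\begin{equation}\label{eq:forest}
E^\p\big[e^{tM_\Lambda}\big]\le2\exp\big((m/R)^2\big)
\end{equation}
whenever $1\le R\le\min\{m,\ep(\p)^{-4/3}\}$ and $\tau:=tR^{3/4}\in[0,\tau_0]$.

As $\xi_x$ takes two values and is centred, we can write
$$e^{tg_x\xi_xu_x}=1+u_x(\beta_x\xi_x+\beta'_x)\qquad\text{with}\quad|\beta_x|\le3t\,,\quad|\beta_x'|\le t^2\,.$$
Expanding the product over $x$ yields
$$E^\p\big[e^{tM_\Lambda}\big]\le1+\sum_{\emptyset\ne W\subseteq\Lambda}\;\sum_{S\subseteq W}(3t)^{|S|}\,t^{2|W\setminus S|}\,\Big|E^\p\Big[\prod_{y\in S}\xi_y\prod_{x\in W}u_x\Big]\Big|\,.$$
We apply Lemma \ref{lem:multi}. If $y\in S$ is isolated in $\mathsf F$, then $d(y)=R$. Otherwise $d(y)$ is the length of a shortest edge of $\mathsf F$ at $y$, by the minimality of the spanning tree, and we let $y$ \emph{mark} one such edge. Each edge receives at most two marks.

Consider the terms with $|W|=k$ and with $q$ trees. We label the points of $W$ by $1,\ldots,k$ in all possible ways, divide by $k!$, and choose a root in each tree. The \emph{pattern} of a term consists of the labels belonging to $S$, the rooted forest on the labels, and the marks. A rooted forest is specified by its roots and by a parent for each other label. So there are at most $2^k\cdot2^kk^{k-q}\cdot4^k$ patterns.

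For a fixed pattern we sum over the positions of the points, keeping only the constraints that the roots lie in $\Lambda$ and that the edges have length in $[1,R]$. A root contributes at most $Cm^2R^{-a}$. An edge with $i\le2$ marks contributes at most the lattice sum
\begin{equation}\label{eq:edge}
\sum_{1\le|w|\le R}|w|^{-(1+i)a}\le CR^{2-(1+i)a}\,,
\end{equation}
since $3a<2$. Altogether, each element of $S$, isolated or not, accounts for one extra factor $R^{-a}$. Hence the pattern contributes at most
$$\frac{C^k}{k!}\Big(\frac mR\Big)^{2q}\big(tR^{2-2a}\big)^{|S|}\big(t^2R^{2-a}\big)^{k-|S|}\le\frac{(C\tau)^k}{k!}\Big(\frac mR\Big)^{2q}\,,$$
where we used $2-2a=\frac34$, $2-a\le\frac32$ and $\tau\le1$. Since $k^{k-q}/k!\le e^kk^{-q}\le e^k/q!$, we arrive at
$$E^\p\big[e^{tM_\Lambda}\big]\le1+\sum_{k\ge1}(C\tau)^k\sum_{q\ge1}\frac{(m/R)^{2q}}{q!}\,.$$
This gives \eqref{eq:forest} if $C\tau_0\le\frac12$.

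Now let $t\ge\ep(\p)$ and put $t_0:=\tau_0m^{-3/4}$. If $t>\tau_0$, the lemma follows from $|M_\Lambda|\le Cm^2$. If $t_0\le t\le\tau_0$, then $R:=(\tau_0/t)^{4/3}$ is admissible in \eqref{eq:forest}. So the logarithm is at most $2(m/R)^2\le Ct^{8/3}m^2$.

Finally, let $t<t_0$. Then $m\le\ep(\p)^{-4/3}$. Applying \eqref{eq:forest} with $R=m$ to $\pm M_\Lambda$ gives $E^\p[e^{t_0|M_\Lambda|}]\le4e$. Moreover, $E^\p[M_\Lambda]=0$, as $u_x$ is independent of $\xi_x$. The exponential series now yields
$$E^\p\big[e^{tM_\Lambda}\big]\le1+(t/t_0)^2\,E^\p\big[e^{t_0|M_\Lambda|}\big]\le1+Ct^2m^{3/2}\,.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We enlarge the picture by the factor $n:=1/\e$, so that the mesh size is $1$. Let $V$ be the set of tiles in $nD$, and let now $\rho:=\theta\dist(\cdot,\partial(nD))$. Constants may depend on $D$ and $\theta$.

We begin by dividing $V$ into blocks. Let $V_0:=\{x\in V:\rho(x)<8\}$, and set $u_x:=1$ for $x\in V_0$. For $m=2,4,8,\ldots$, divide $\{x\in V:4m\le\rho(x)<8m\}$ into blocks $\Lambda$ by means of a square grid of side length $m_\Lambda:=m$. For $x\in\Lambda$, define $u_x$ by \eqref{eq:u}, where $z=z_\Lambda$ is the centre of the grid square. Then $u_x=1$ for every exposed tile $x$.

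The variables $u_x$ and $\xi_x$, $x\in\Lambda$, depend only on the disc of radius $4m_\Lambda$ around $z_\Lambda$. As $\rho$ is $\frac12$-Lipschitz, we have $m_\Lambda\le\rho\le11m_\Lambda$ on that disc. So the discs lie in $nD$, intersecting discs have comparable radii, and each disc meets a bounded number of others. Integrating $\rho^{-1/2}$ over the discs and over the tiles of $V_0$, we get
$$|V_0|+\sum_\Lambda m_\Lambda^{3/2}\le C\int_{nD}\rho^{-1/2}\le Cn^{3/2}\,.$$
Since $m_\Lambda\le Cn$, also $\sum_\Lambda m_\Lambda^2\le Cn^2$.

Let $\ep:=\ep(\p)$, which we may assume to be positive. For $s\in[0,1]$, let $P_s$ be the measure with parameters $\p_s:=\frac12+s(\p-\frac12)$. We centre the $\xi_x$ with respect to $P_s$ and define
$$M:=\sum_{x\in V}g_x\xi_xu_x\,,\qquad g_x:=\frac{\p(x)-\frac12}{6\ep\,\p_s(x)(1-\p_s(x))}\in[-1,1]\,.$$
The blocks can be split into a bounded number of classes, each with pairwise disjoint discs. Within a class, the sums $M_\Lambda$ are independent. We treat $V_0$ as one more class, whose terms are independent, bounded and centred. H\"older's inequality, Lemma \ref{lem:exp} and Hoeffding's lemma for $V_0$ give
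\begin{equation}\label{eq:global}
\log E_s\big[e^{\pm tM}\big]\le C\big(t^2n^{3/2}+t^{8/3}n^2\big)\qquad\text{for all }t\ge\ep\,.
\end{equation}

Now let $B$ be thin. Then $(1-u_x)\1_B$ does not depend on the colour of $x$, and so $E_s[\xi_x(1-u_x)\1_B]=0$. Differentiating the product measure, we obtain
$$\frac d{ds}P_s[B]=6\ep\sum_{x\in V}g_x\,E_s[\xi_x\1_B]=6\ep\,E_s[M\1_B]\,.$$
Put $H(s):=1+\log(1/P_s[B])$. By Jensen's inequality under $P_s[\,\cdot\mid B]$,
$$|H'(s)|=6\ep\,\big|E_s[M\mid B]\big|\le\frac{6\ep}t\Big(H(s)+\max_\pm\log E_s\big[e^{\pm tM}\big]\Big)\,.$$
Let $N:=\ep n^{3/4}$ and $f(s):=(H(s)+N^{8/3})^{3/8}\ge\max\{1,N\}$. We choose $t:=f(s)n^{-3/4}\ge\ep$. Then \eqref{eq:global} yields $|H'|\le CNf^{5/3}$, and hence
$$|f'|=\tfrac38f^{-5/3}|H'|\le CN\,.$$
As $0\le f-H^{3/8}\le N$, we conclude that $|H(1)^{3/8}-H(0)^{3/8}|\le(C+1)N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:equiv}]
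Let $h_\iota:=(1+\log(1/P^\iota_\e[B]))^{3/8}$. Comparing both measures with $P^0_\e$ gives $h_\la\ge h_\mu-C$. This implies $h_\la^{8/3}\ge\beta h_\mu^{8/3}-C'_\beta$, which is \eqref{eq:holder}.

Let $\nu^\mu$ and $\nu^\la$ be the limit laws. Let $F$ be closed, and let $O$ be its open $\de$-neighbourhood. The events $\{X_\e\in O\}$ are thin, so \eqref{eq:holder} and the Portmanteau theorem give $\nu^\la[F]\le\nu^\la[O]\le C_\beta\,\nu^\mu[\overline O]^\beta$. Letting $\de\to0$ and using inner regularity, we get $\nu^\la[F]\le C_\beta\,\nu^\mu[F]^\beta$ for all Borel sets $F$.

In particular, there is a density $f=d\nu^\la/d\nu^\mu$. It satisfies
$$y\,\nu^\mu[f>y]\le\nu^\la[f>y]\le C_\beta\,\nu^\mu[f>y]^\beta\,,$$
and thus $\nu^\mu[f>y]\le(C_\beta/y)^{1/(1-\beta)}$. As $\beta<1$ is arbitrary, all moments are finite. The roles of $\mu$ and $\la$ can be interchanged.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
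Each path in (a)--(c) is the extremal one, within a fixed family of paths, among those having a given colour, say blue. Suppose that it depends on the colour of $x$, and consider the extremal path when $x$ is blue. It contains $x$, since otherwise it would remain blue and extremal when $x$ is yellow. Following it from $x$ in both directions gives two disjoint blue arms. By extremality, a yellow path leads from a neighbour of $x$ to the boundary. So $x$ is exposed for $\theta=\frac12$.

The pivotal set in (a) is the intersection of the lowest and the highest blue crossing, if these exist. Otherwise it is the intersection of the leftmost and the rightmost vertical yellow crossing. Hence it is thin as well.

For (d), we choose $\theta$ with $\theta\diam D\le\de/7$. By symmetry, it suffices to consider the blue perimeters $\G(K)$ of yellow clusters $K$. Every tile of $\G(K)$ is adjacent to $K$. Let $x$ be a tile which is not exposed, and let $\omega^b$ and $\omega^y$ be the configurations with $x$ blue and yellow, respectively. In $\omega^b$, the tile $x$ lies on no blue perimeter of diameter at least $\de/3$, because the perimeter and its cluster would provide three arms to distance $\de/7$.

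Let $K'$ be a finite yellow cluster of $\omega^b$ with $\diam\G(K')\ge\de/3$, and let $K\supseteq K'$ be the corresponding cluster of $\omega^y$. The circuit $\G(K')$ is still blue in $\omega^y$, so it goes around $K$. Conversely, every blue circuit of $\omega^y$ around $K$ is a blue circuit of $\omega^b$ around $K'$. Thus $\G(K)=\G(K')$.

This shows that every blue perimeter of $\omega^b$ with diameter at least $\de$ is also one of $\omega^y$. If, on the other hand, $K$ is a yellow cluster of $\omega^y$ with $\diam\G(K)\ge\de$, then $K\setminus\{x\}$ has a component $K'$ of diameter at least $\de/3$. Again $\G(K)=\G(K')$. So the two collections agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sle}]
We regard $\gamma_\e$ and $\ell_\e$ as compact sets with the Hausdorff metric. After passing to a further sub-sequence, the pair $(\gamma_\e,\ell_\e)$ converges in law under both $P^\la_\e$ and $P^0_\e$. By Lemma \ref{lem:thin}(c) and Corollary \ref{cor:equiv}, the two limit laws of $\ell_\e$ are equivalent, and the densities have all moments. This property passes to images under a measurable map. It therefore suffices to show that $U(\gamma)=U(\ell)$ almost surely for either limit $(\gamma,\ell)$. We may assume that the convergence is almost sure.

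Every tile of $\ell_\e$ touches $\gamma_\e$. So $\ell\subseteq\gamma$ and $U(\gamma)\subseteq U(\ell)$.

Conversely, take a curve in $\overline\DD\setminus\ell$ which starts on the open right arc, and suppose that it meets $\gamma$. It has positive distance from $\ell$. For small $\e$, we can thus follow it by a path of tiles which avoids $\ell_\e$ and leads through $\DD_\e$ from the right arc to a blue tile on the left side of $\gamma_\e$. From there we can continue along blue tiles to the left arc. This is impossible, since $\ell_\e$ meets every path through $\DD_\e$ from the right arc to the left arc. Hence the curve avoids $\gamma$, and $U(\ell)\subseteq U(\gamma)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bias}]
We interpolate linearly between the two parameter functions. Let $x$ be a tile within distance $r/100$ of the centre of the top bar of $\Ann(\frac14Q)$. Consider the event that
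\begin{itemize}
\item two yellow paths in the upper half of $Q$ join $x$ to the inner and to the outer boundary of $\Ann(\frac14Q)$,
\item a blue path forms, together with $x$, a circuit in $\Ann(\frac14Q)$, and
\item two disjoint blue paths in the lower half of $Q$ lead from $\frac18Q$ to $\partial Q$.
\end{itemize}
It is obtained from four separated arms of $x$ by gluing along finitely many corridors of fixed shape. By Fact \ref{f:glue}, its probability is at least $c(\e/r)^{5/4}$ under each interpolating measure. On this event, $x$ is pivotal for $F_\G$, whatever $\G$ is.

There are at least $c(r/\e)^2$ such tiles, and $F_\G$ is increasing. Russo's formula and \eqref{eq:gap} give
$$P^\la_\e[F_\G]-P^\mu_\e[F_\G]\ge c\,\sigma\e^{3/4}\,(r/\e)^2(\e/r)^{5/4}=c\,\sigma r^{3/4}\,.$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
For a union $G\supseteq\frac12Q$ of grid squares, let $F'_G$ be the event that some blue circuit in $\Ann(\frac14Q)$ is joined by $j$ disjoint blue paths to tiles meeting $\partial G$. We set $\psi_\e(G):=P^\mu_\e[F'_G]$. For $G=G_\de(\G)$, this event contains $F_\G$ and depends only on the tiles strictly inside $\G$. These tiles are independent of $\{\G_Q=\G\}$. Hence
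\begin{equation}\label{eq:diff}
E^\mu_\e\big[\,|\psi_\e(G_\de(\G_Q))-\phi_\e(\G_Q)|\,;\,\G_Q\text{ exists}\big]=P^\mu_\e\big[\G_Q\text{ exists},\ F'_{G_\de(\G_Q)}\setminus F_{\G_Q}\big]\,.
\end{equation}

Suppose that the event on the right occurs, and let $\G'$ be a circuit as in the definition of $F'$. By Menger's theorem, at most $j-1$ tiles suffice to meet all blue paths from $\G'$ to $\G_Q$. Call this tile $v$, if there is one. One of the $j$ paths from $\G'$ to $\partial G_\de(\G_Q)$ avoids $v$; call it $\pi$. After removal of $v$, the blue cluster of $\pi$ does not meet $\G_Q$, and so it lies strictly inside $\G_Q$.

Let $\de$ and then $\e$ be small. The end of $\pi$ is within distance $2\de$ of $\G_Q$, and within distance $\de$ of a vertex $z$ of the grid. Consider any annulus around $z$, with radii between $4\de$ and $r/10$, which does not contain $v$. It is crossed once by $\pi$ and twice by $\G_Q$. The crossing by $\pi$ is not connected in blue to the other two inside the annulus. So its blue cluster in the annulus is bordered by two disjoint yellow crossings, which lie inside $\G_Q$. This makes five arms.

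Moreover, every tile of the outermost circuit $\G_Q$ is joined to $\partial Q$ by a yellow path outside $\G_Q$. If $\dist(z,\partial Q)\ge2\de^{1/10}$, this gives a sixth arm up to radius $\de^{1/10}$.

We sum over $z$ and over the dyadic scale of $|v-z|$, and apply Fact \ref{f:arm} below and above that scale. Only $C\de^{1/10-2}$ vertices $z$ are within distance $2\de^{1/10}$ of $\partial Q$. With constants depending on $Q$, it follows that \eqref{eq:diff} is at most
$$C\log(1/\de)\Big(\de^{-2}\big(\de^{9/10}\big)^{35/12}+\de^{1/10-2}\,\de^2\Big)\,,$$
which tends to zero. This proves the lemma for $\iota=\mu$. The event in the lemma is determined by $\G_Q$, so it is thin by Lemma \ref{lem:thin}(b). The case $\iota=\la$ now follows from \eqref{eq:holder}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bb}]
Let $Z:=Z^j_\e$ and $\zeta>0$. We will construct an event, determined by a finite set of coordinates of $\Phi(Z)$, which for small $\e$ has $P^\mu_\e$-probability at most $3\zeta$ and $P^\la_\e$-probability at least $1-3\zeta$. The event may depend on $\e$, but the set of coordinates will not. The corresponding marginals of the limits then have total variation distance at least $1-6\zeta$, which proves the theorem.

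We start with the decoupling by circuits. A circuit stays connected when one tile is removed. Together with Menger's theorem, this has three consequences. First, a blue circuit $\G$ lies in $Z$ if and only if it is joined to the complement of $D_\e$ by $j$ disjoint blue paths. Second, if $\G\subseteq Z$, then a blue circuit inside $\G$ lies in $Z$ if and only if it is joined to $\G$ by $j$ disjoint blue paths. Third, given blue circuits in disjoint squares, the colours strictly inside them are irrelevant for deciding which of these circuits lie in $Z$. Indeed, a path avoiding a given tile can be rerouted along the circuits so that it still avoids that tile.

Call a square $Q$ \emph{good} if $\Ann(Q)$ contains a circuit of tiles of $Z$. Equivalently, $\G_Q$ exists and lies in $Z$. Fix a large integer $b$. Let $\mathcal Q_k$ be the partition of $D$ into squares of side length $b^{-k}$, and let $Y_k$ be the number of good squares in $\mathcal Q_k$. Let $\mathcal F_k$ be generated by the circuits $\G_Q$, $Q\in\mathcal Q_k$, and by the colours of all tiles not strictly inside one of them. The set of good squares in $\mathcal Q_k$ is $\mathcal F_k$-measurable. Given $\mathcal F_k$, the remaining colours are independent and have their original laws.

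Next we show that there are many good squares. Let $P$ be either of the two measures. For a good $Q\in\mathcal Q_k$, count the good squares of $\mathcal Q_{k+1}$ contained in $\frac14Q$. Given $\mathcal F_k$, these counts are independent and at most $b^2$. By RSW, the FKG inequality and Fact \ref{f:bb}, each of them has conditional mean at least $cb^{2-3/8}$ for small $\e$, where $c$ does not depend on $b$ or $k$. We choose $b$ so large that this is at least $2b^{8/5}$. Chebyshev's inequality gives
\begin{equation}\label{eq:growth}
P\big[Y_k\ge y,\ Y_{k+1}<b^{8/5}y\big]\le b/y\qquad\text{for }y\ge1\,.
\end{equation}

Take $y:=4b/\zeta$. A square of $\mathcal Q_k$ at the bottom side of $D$ is good if its annulus contains a blue circuit which is joined to that side by two disjoint blue paths within the square. These $b^k$ events are independent and have probability at least $c$. So there is $k_0$ with $P[Y_{k_0}<y]\le\zeta/2$ for small $\e$. Iterating \eqref{eq:growth}, we obtain for each fixed $k\ge k_0$ and small $\e$
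$$P\big[Y_k\ge y\,b^{8(k-k_0)/5}\big]\ge1-\zeta\,.$$
Since $8/5>3/2$, we can fix $k$ so large that, with $r:=b^{-k}$, the event
\begin{equation}\label{eq:many}
c_1^2r^{3/2}Y_k\ge16/\zeta\qquad\text{and}\qquad c_1r^{3/4}Y_k\ge4
\end{equation}
has probability at least $1-\zeta$ under both measures.

Now consider the statistic
$$T:=\sum_{Q\in\mathcal Q_k\text{ good}}\big(\1\{\tfrac14Q\text{ is good}\}-\phi_\e(\G_Q)\big)\,.$$
If $Q$ is good, then $\frac14Q$ is good if and only if $F_{\G_Q}$ occurs. Given $\mathcal F_k$, the terms are therefore independent, and the variance of $T$ is at most $Y_k$. The conditional mean is $0$ under $P^\mu_\e$. By Lemma \ref{lem:bias}, it is at least $c_1r^{3/4}Y_k$ under $P^\la_\e$. Using \eqref{eq:many} and Chebyshev's inequality, we get
$$P^\mu_\e\big[\text{\eqref{eq:many} holds},\ T<\tfrac14c_1r^{3/4}Y_k\big]\ge1-2\zeta\,,\qquad P^\la_\e\big[\text{\eqref{eq:many} holds},\ T>\tfrac34c_1r^{3/4}Y_k\big]\ge1-2\zeta\,.$$

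Let $T'$ be obtained from $T$ by replacing $\phi_\e(\G_Q)$ with $\psi_\e(G_\de(\G_Q))$. As $\mathcal Q_k$ is finite, Lemma \ref{lem:approx} allows us to fix $\de$ such that $|T-T'|\le1$ with probability at least $1-\zeta$, under both measures and for all small $\e$. Then the event $\{T'>\frac12c_1r^{3/4}Y_k\}$ has the required probabilities.

Finally, the goodness of $Q$ and of $\frac14Q$ are coordinates of $\Phi(Z)$. If $Q$ is good, a grid square $G$ belongs to $G_\de(\G_Q)$ if and only if the coordinate at $(Q,\overline{\frac12Q}\cup G)$ equals $1$. So our event is determined by a fixed finite set of coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $Q_k$, $k\in\N$, be the open squares of a Whitney decomposition of $D$ whose side lengths $r_k$ are at most $1$. They are disjoint, and $\dist(\cdot,\partial D)$ is comparable to $r_k$ on $Q_k$. Only finitely many squares have been left out, so $I(D)=\infty$ means $\sum_kr_k^{3/2}=\infty$.

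Let the $k$-th coordinate of $X_\e$ indicate whether there is a blue circuit in $\Ann(\frac14Q_k)$. If $r_k\ge400\e$, a tile which is pivotal for this event has two blue arms and one yellow arm to distance $r_k/40$. If $r_k<400\e$, it is within distance $C\e$ of $\partial D$. Hence $X_\e$ is thin for a sufficiently small absolute constant $\theta$.

The coordinates are independent, so both limit laws are product measures. By Lemma \ref{lem:bias} with $j=0$, the means of their $k$-th coordinates differ by at least $c_1r_k^{3/4}$. The squares of these differences are not summable. By Kakutani's theorem, the limits are mutually singular.
\end{proof}

\end{document}
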